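# Locally perturbed Lorentz gases with infinite horizon: a proof of Szász's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Change finitely many scatterers of a planar periodic Lorentz gas. We couple the perturbed and periodic particles so that, almost surely, their distance at time $t$ is $O(\log^{21}t)$. For infinite horizon this proves Szász's conjecture that the superdiffusively scaled perturbed process converges to Brownian motion, answering Sinai's 1981 question in that case. We also prove ergodicity and a Darling–Kac law for the perturbed gas.

## 1. The problem and the results

A *scatterer* is a compact convex planar set whose boundary is $C^3$ with positive curvature. Let $Q$ be the complement of a locally finite, $\mathbb Z^2$-periodic family of disjoint scatterers. We assume either that free flights are bounded (*finite horizon*) or that $Q$ contains two non-parallel lines (*infinite horizon*). The latter is the usual condition for a non-degenerate superdiffusive covariance.

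Obtain $Q'$ by deleting finitely many scatterers and adding finitely many, keeping them disjoint. The change need not be small, and new scatterers may block corridors.

Let $T:M\to M$ and $T':M'\to M'$ be the collision maps. They preserve measures $\mu,\mu'$ of the form $\mathrm{const}\cdot\cos\varphi\,dr\,d\varphi$, with the same constant. Choose one unchanged scatterer from each translation class, let $Y\subset M\cap M'$ be the set of collisions on these, and normalize so that $\mu(Y)=\mu'(Y)=1$. Write $q_n,t_n$ for the place and time of the $n$th collision and $q(t)$ for the position at time $t$, with primes for $Q'$.

For the periodic gas, $q_{\lfloor n\cdot\rfloor}/b_n$ converges to a Brownian motion with non-degenerate covariance $\Sigma$. Here $b_n=\sqrt n$ for finite horizon [BS, BSC] and $b_n=\sqrt{n\log n}$ for infinite horizon [SV2, CD]. In the two cases put, respectively,
$$a_n=\frac{\log n}{2\pi\sqrt{\det\Sigma}},\qquad a_n=\frac{\log\log n}{2\pi\sqrt{\det\Sigma}}.$$

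### Previous results

Sinai asked in 1981 whether the Brownian limit survives a local perturbation. For finite horizon, Dolgopyat, Szász and Varjú proved that it does [DSV2]. Recurrence and ergodicity [Le] and mixing properties [DN, CL] are also known in that case.

For infinite horizon the invariance principle was known only for random walk models, by Paulin and Szász [PS]. Szász [Sz, §4.2] conjectures that the perturbed gas (1) satisfies the same invariance principle as the periodic one and (2) is recurrent. A note added in proof there reports that Lenci can prove (2). To my knowledge, (1) has remained open.

### New results

**Theorem 1.** Let $\nu'\ll\mu'$ and $\nu\ll\mu$ be probability measures. There is a coupling $(x,y)$ of $\nu'$ and $\nu$ such that, almost surely,
$$|q'_n(x)-q_n(y)|+|t'_n(x)-t_n(y)|=O(\log^{21}n),\tag{1}$$
and $|q'(t,x)-q(t,y)|=O(\log^{21}t)$. The implied constants are random.

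**Corollary 2 (Szász's conjecture).** For infinite horizon and every probability $\nu'\ll\mu'$, the linear interpolation of $k/n\mapsto q'_k/\sqrt{n\log n}$ converges weakly in $C([0,\infty),\mathbb R^2)$ to Brownian motion with covariance $\Sigma$.

The corollary is immediate from Theorem 1 and [CD]. Theorem 1 also transfers almost sure results, such as the generalized law of the iterated logarithm of [BT]. For finite horizon it strengthens the weak convergence of [DSV2]. The exponent 21 is not optimized.

Write $x_k=T'^kx$ and $S_nf(x)=\sum_{k<n}f(x_k)$.

**Theorem 3.** The map $T'$ is conservative and ergodic. For $f\in L^1(\mu')$:

1. Under every probability $\nu'\ll\mu'$, $S_nf/a_n$ converges in law to $\mathcal E\int f\,d\mu'$, where $\mathcal E$ is exponential with mean one.
2. $S_nf=O(\log^2n)$ almost everywhere.

Moreover, the first return time $R$ to $Y$ satisfies $\mu'(Y\cap\{R>n\})\sim1/a_n$.

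The exponential law and the return time asymptotics were known for periodic tables [DSV1, PTe, Pe].

### The idea

Phalempin [Ph] studies differential equations perturbed by a localized, zero-integral observable of a Lorentz gas, and shows that the error accumulates on the clock of the local time. His tool, which builds on Pène and Thomine [PTh], splits the local limit theorem into a term independent of the starting point and a summable remainder. The zero integral cancels the first term.

We apply this to a perturbation of the dynamics itself. Since both tables preserve Liouville measure, the defect enters the equation for the periodic Green function as a zero-integral observable (Section 5). This shows that visits to the defect are rare (Section 6). Each visit then costs the coupling only a logarithmic number of steps (Section 7).

## 2. Quoted results

Constants $C,c>0$ never depend on the location in the table.

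### Local hyperbolicity

Let $\mathcal K_{\min},\mathcal K_{\max}$ bound the curvatures in both tables, and let $\tau_{\min}>0$ bound the free flight $\tau$ from below. Cut the collision space $M'_O$ of each scatterer $O$ into the strips
$$\mathbb H_0=\{|\varphi|<\tfrac\pi2-k_0^{-2}\},\qquad \mathbb H_{\pm k}=\{(k+1)^{-2}<\tfrac\pi2\mp\varphi<k^{-2}\},\quad k\ge k_0 .$$
A *u-curve* lies in one strip, has slope in $[\mathcal K_{\min},\mathcal K_{\max}+1/\tau_{\min}]$, and has uniformly bounded curvature. We measure length $|\cdot|$ on it by the angle of the outgoing velocity, which is uniformly equivalent to arclength. A *standard pair* is a u-curve with a probability density whose logarithm is $\frac13$-Hölder with a fixed constant. A stable (unstable) manifold is *homogeneous* if each of its forward (backward) images lies in one strip.

We use the following facts and their time reversals [CM, Chapters 4–5].

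- **(L1)** Rays of a u-curve that differ in angle by $d\alpha$ are between $t\,d\alpha$ and $(t+C)\,d\alpha$ apart after distance $t$. The image of a u-curve is a countable union of u-curves, its *components*. The expansion factor lies between $\max(\Lambda,c\tau/\cos\varphi_1)$ and $C\tau/\cos\varphi_1$, where $\varphi_1$ is the landing angle and $\Lambda=1+2\mathcal K_{\min}\tau_{\min}$.
- **(L2)** On each component of the $n$th image of a u-curve, the logarithm of the Jacobian of the inverse map is $\frac13$-Hölder, uniformly in $n$.
- **(L3)** Holonomy between u-curves along homogeneous stable manifolds is absolutely continuous. Where corresponding points and tangent lines are $O(\delta)$ apart, its Jacobian is $1+O(\delta^{1/3})$.
- **(L4)** If almost every point has a homogeneous unstable manifold, the maximal ones form a measurable partition whose conditional measures are standard pairs.

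These facts are local. Their constants depend on the $C^3$ and curvature bounds, $\tau_{\min}$ and $k_0$, and they need neither periodicity nor an upper bound on $\tau$. The growth lemma and ergodicity do depend on the whole table, and we prove them below.

### Corridors

There is a finite set of *corridor vectors* in $\mathbb Z^2$ with the following property [Bl, SV2]. A segment in $Q$ of length $t\ge C$ makes an angle at most $C/t$ with one of them. If it ends on a scatterer, then $\cos\varphi_1\le Ct^{-1/2}$.

### The periodic gas

Put $\bar\mu=\mu|_Y$. The *symbol* $\omega_j(y)$ is the pair of scatterers of $T^jy$ and $T^{j+1}y$, modulo simultaneous translation. Under $\bar\mu$ the *itinerary* $(\omega_j)_{j\ge0}$ is stationary. Define $\kappa_k(y)\in\mathbb Z^2$ by $T^ky\in Y+z+\kappa_k(y)$ for $y\in Y+z$, and set $c_k=\bar\mu(\kappa_k=0)$.

By [SV1, SV2, PTe], $T$ is conservative and $c_k\sim(2\pi\sqrt{\det\Sigma}\,b_k^2)^{-1}$. Hence $a(s):=\sum_{k\ge0}s^kc_k$ satisfies
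$$a(e^{-\lambda/n})\sim a_n\quad\text{for every }\lambda>0.\tag{2}$$

For $f$ on $Y$ with $\frac13$-Hölder norm $\|f\|$, bounded measurable functions $H$ of the itinerary, and $u\in[-\pi,\pi]^2$,
$$|\bar\mu(f\,H\circ T^k)-\bar\mu(f)\bar\mu(H)|\le Ce^{-ck}\|f\|\|H\|_\infty,\qquad |\bar\mu(fe^{iu\cdot\kappa_k})|\le Ce^{-ck|u|^2}\|f\|.\tag{3}$$

We recall how (3) follows from the Young tower [Yo, Ch, SV1, SV2, PTe]. The transfer operator $P$ of the quotient tower map $F$ has a spectral gap, and $P_u=P(e^{iu\cdot\kappa_1}\,\cdot)$ satisfies $\|P_u^n\|\le Ce^{-cn|u|^2}$. Also $\|P^{2j}g\|\le C\|g\|_\infty$ when $g$ is constant on $2j$-cylinders (compare [Ph, Lemma 4.2]). The lift of $f\circ T^j$, with $f$ extended periodically, is uniformly within $Ce^{-cj}\|f\|$ of such a function $f_j$. Up to this error, the two integrals in (3) are
$$\int H\,P^{k-j}P^{2j}f_j\quad\text{and}\quad\int P_u^{k-j}P^{2j}(f_j\,e^{iu\cdot\kappa_j}\circ F^j).$$
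Taking $j=\lfloor k/2\rfloor$ gives (3).

## 3. Unstable curves in the perturbed table

Everything in this section also applies with $Q'=Q$. Fix a closed disc $D$ containing all deleted and added scatterers.

A flight in $Q'$ has at most two pieces outside $D$, and these lie in $Q$. So a flight of length $t\ge C$ is still within angle $C/t$ of a corridor direction. We obtain:

- **(G1)** $|W\cap\{\tau>t\}|\le C/t$ for every u-curve $W$.
- **(G2)** The scatterers reachable in one flight from a given scatterer lie within bounded distance of boundedly many lines. Any disc of radius $L$ therefore meets at most $C(1+L)$ of them.
- **(G3)** A flight of length $t$ landing at distance $\varrho$ from $D$ has $\cos\varphi_1\le C(1+\min(t,\varrho))^{-1/2}$.

For a component $V$ of $T'^nW$, let $J(V)$ be the supremum on $V$ of the Jacobian of $T'^{-n}$. Put $\mathcal Z_n(W)=\sum_VJ(V)$.

**Lemma 4 (growth).** If $k_0$ is large enough, then $\mathcal Z_n(W)\le C$ for all u-curves $W$ and all $n$.

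*Proof.* We first find $\delta_0>0$ and $\vartheta<1$ such that $\mathcal Z_1(W)\le\vartheta$ whenever $|W|\le\delta_0$.

By (L1), the rays of $W$ that would meet a given scatterer at distance $t$, if unobstructed, form an interval of length at most $C/t$. Consider those that actually land on it. A gap between two of their intervals contains the whole shadow of a nearer scatterer, so has length at least $c/t$. There are therefore at most $C$ landing intervals. Each has a monotone image, which contributes at most one component per strip.

Sum $J\le C\cos\varphi_1/t$ over the strips allowed by (G3). This scatterer then contributes at most $Ct^{-1}(1+\min(t,\varrho))^{-1/4}$. By (G2) and Hölder's inequality, the reachable scatterers with $t>L$ contribute at most
$$C\sum_{t>L}t^{-5/4}+C\Big(\sum_{t>L}t^{-8/7}\Big)^{7/8}\Big(\sum(1+\varrho)^{-2}\Big)^{1/8}\le CL^{-1/8},$$
with $C$ independent of $k_0$.

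Now take $\delta_0$ small in terms of $L$ and $k_0$. Each scatterer with $t\le L$ has at most one landing interval. If a ray lands on it in $\mathbb H_0$, then all rays of $W$ point at it. Two scatterers at which all rays point are met in the same order by every ray, so only one of them can be landed on. Thus at most one component with $t\le L$ lies in $\mathbb H_0$, and
$$\mathcal Z_1(W)\le\Lambda^{-1}+CL/k_0+CL^{-1/8}.$$
Choosing $L$, then $k_0$, then $\delta_0$ gives the claim.

Cutting an arbitrary u-curve into pieces of length at most $\delta_0$ gives $\mathcal Z_1(W)\le\vartheta+C|W|$. By (L2),
$$\mathcal Z_{n+1}(W)\le\sum_{V\subset T'^nW}J(V)(\vartheta+C|V|)\le\vartheta\mathcal Z_n(W)+C|W|.$$
Lengths of u-curves are bounded, so the lemma follows. ∎

Suppose a set $E$ satisfies $|E\cap V|\le\varepsilon$ for every u-curve $V$. Then for all $W$, $O$ and $n\ge0$,
$$|W\cap T'^{-n}E|\le C\varepsilon,\qquad \mu'(M'_O\cap T'^{-n}E)\le C\varepsilon.\tag{4}$$
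The first bound follows from Lemma 4. For the second, foliate each strip by parallel straight u-curves and use that the density of $\mu'$ on $\mathbb H_{\pm k}$ is $O(k^{-2})$. By (G1), we may take $E=\{\tau>t\}$ and $\varepsilon=C/t$.

Let $r^s(x)$ be the distance from $x$ to the nearer end of its homogeneous stable manifold, with $r^s(x)=0$ if there is none.

**Lemma 5.** For all $W$, $m\ge0$ and $\varepsilon>0$, we have $|\{x\in W:r^s(x_m)<\varepsilon\}|\le C\varepsilon$.

*Proof.* We may assume $\varepsilon$ is small. Let $N_\varepsilon(x)$ be the convex hull of the disc of radius $\varepsilon$ about $q'_0(x)$ and the disc of radius $\varepsilon/\tau(x)$ about $q'_1(x)$. Let $B_\varepsilon$ consist of the points $x$ that are within $\varepsilon$ of a strip boundary, or for which $N_\varepsilon(x)$ meets a third scatterer. We claim that $|B_\varepsilon\cap V|\le C\varepsilon$ for every u-curve $V$.

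Strip boundaries are handled by transversality. Suppose that $N_\varepsilon(x)$ meets a third scatterer $O$ farther than a large constant $L$ from $D$ and from both ends of the flight. The flight is then within angle $C/L$ of a corridor vector $\xi$. The translates $O\pm\xi$ are scatterers of $Q'$ lying alongside the flight. They are on the same side of it as $O$, since their transverse displacement is less than the width of $O$.

On that side $N_\varepsilon(x)$ is bounded by a straight line, so one of the translates also meets $N_\varepsilon(x)$. Continuing in that direction, we may assume that $O$ is within $L$ of the start, of $D$, or of the end.

There are boundedly many scatterers near the start or near $D$. By (L1), the rays missing one of them by at most $C\varepsilon$ have total length $O(\varepsilon)$. For each landing scatterer at distance $t$ there are boundedly many scatterers near the end. There $N_\varepsilon$ has width $O(\varepsilon/t)$, so the corresponding rays have total length $O(\varepsilon/t^2)$. Summing with (G2) proves the claim.

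Next suppose that $x_j\notin B_{\varepsilon\Lambda^{-j}}$ for all $j\ge0$. Take a stable curve through $x_n$ crossing its strip. Pull it back $n$ times, always keeping the component containing the orbit point. Suppose an endpoint of the result lies within $\eta\varepsilon$ of $x$. By (L1), its $j$th image is within $C\eta\varepsilon\Lambda^{-j}$ of $x_j$, and its next image is within $C\eta\varepsilon\Lambda^{-j}/\tau(x_j)$ of $x_{j+1}$. For a small constant $\eta$, its orbit meets neither a strip boundary nor a third scatterer, so it cannot be an endpoint.

As $n\to\infty$ these curves converge to a stable manifold, as in [CM, Chapter 4]. Hence $r^s(x)\ge c\varepsilon$. Apply this to $x_m$ and sum (4) over $j$. ∎

By time reversal, almost every $x$ has a maximal homogeneous unstable manifold $W(x)$, and $\mu'(M'_O\cap\{|W(x)|<\varepsilon\})\le C\varepsilon$. In particular,
$$\int_{M'_O}|W(x)|^{-1/2}\,d\mu'\le C.\tag{5}$$

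Let $\mathcal F_0$ be the σ-algebra of this partition and put $\mathcal F_k=T'^{-k}\mathcal F_0$. These σ-algebras increase to the full σ-algebra mod 0, and $\mathcal F_k$ determines the scatterers hit up to time $k$. The atoms of $\mathcal F_1$ are the curves $V(x)=T'^{-1}W(x_1)$. By (L4), the law of $x_k$ given $\mathcal F_k$ is a standard pair on $W(x_k)$. Given $\mathcal F_{k+1}$, it is a standard pair on $V(x_k)$.

Let $A'\in\mathcal F_1$ be the set of $x$ such that the convex hull of the scatterers of $x$ and $T'x$ meets $D$. Define $A\subset M$ in the same way using $T$. Then
$$M\setminus A=M'\setminus A',\qquad\text{and } T=T'\text{ on this set.}\tag{6}$$
For infinite horizon $A'$ may be unbounded. Fix $\gamma=1/20$ and put
$$\langle x\rangle=1+|q'_0(x)|+|q'_1(x)|,\qquad U(x)=\langle x\rangle^\gamma\big(|V(x)|^{-\gamma}+|W(x_1)|^{-\gamma}\big).$$

**Lemma 6.** We have $\mu'(A'\cap\{\langle x\rangle\ge t\})\le C/t$ for $t\ge1$, and $\int_{A'}U\,d\mu'<\infty$.

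*Proof.* Flights from $A'$ meet a fixed larger disc. If $\langle x\rangle\ge t$ with $t$ large, the flight crosses the boundary of that disc within angle $C/t$ of a corridor direction. The Liouville flux of such crossings is $O(1/t)$, which proves the first statement.

A u-curve has length at most $C\cos\varphi$ at each of its points. So (L1) gives $|W(x_1)|\le C\tau|V(x)|/|W(x_1)|$, and hence $U\le C\langle x\rangle^{2\gamma}|W(x_1)|^{-2\gamma}$. Use Hölder's inequality, invariance of $\mu'$, and (5) on $O(4^j)$ scatterers. The integral of $U$ over $A'\cap\{2^j\le\langle x\rangle<2^{j+1}\}$ is then at most
$$C2^{j/10}(2^{-j})^{4/5}(4^j)^{1/5}=C2^{-3j/10},$$
which is summable. ∎

## 4. Conservativity and ergodicity

**Conservativity.** Let $x\in A'$ and $x_1\notin A'$. By (6), $x_1\in TA$. Since $T$ is conservative, the $T$-orbit of almost every such $x_1$ enters $A$. Until then it is also the $T'$-orbit, and the entry point belongs to $A'$. So almost every point of $A'$ returns to $A'$ infinitely often.

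Since $\mu'(A')<\infty$, almost every orbit meeting $A'$ lies in the conservative part. The remaining orbits are $T$-orbits. Thus $T'$ is conservative.

**Ergodicity.** We follow the scheme of Hopf and Sinai. Fix an integrable $w>0$ that is constant on each $M'_O$. For Lipschitz $f$ with compact support, the forward and backward limits of $S_nf/S_nw$ exist and agree almost everywhere, by Hopf's ratio theorem. They are constant on stable and unstable manifolds, respectively. It suffices to show that every superlevel set $E$ of such a limit is null or conull. The set $E$ is invariant and, after removal of a null set, saturated by both families of manifolds.

Call $x$ *$m$-regular* if the collisions $x_j$, $|j|\le m$, exist and are not tangential. Then $T'^{\pm m}$ are smooth near $x$. Consider a square of side $\delta$ in a sufficiently small disc about such a point. By uniform transversality, there is a constant $C_0$ such that a stable and an unstable curve must intersect if each extends $C_0\delta$ on both sides of a point of the square.

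If $r^s(T'^my)\ge CC_0\delta\Lambda^{-m}$, pulling back gives a stable manifold of the required size through $y$. Foliate the square by straight unstable segments, each consisting of at most two u-curves. By Lemma 5, this condition fails on a fraction at most $C\Lambda^{-m}$ of the square. Fix $m$ so that the fraction is at most $1/10$. **This $m$ does not depend on the point.**

The same argument applies to unstable manifolds. So on at least $4/5$ of the square both manifolds have the required size. On that subset $1_E$ is almost everywhere constant, by (L3) and (L4).

The density of $E$ in every such square is therefore at most $1/5$ or at least $4/5$. This density depends continuously on the square, so the same alternative holds for all of them. By Lebesgue's density theorem, $E$ is null or conull near every $m$-regular point.

If a non-tangential $x$ has no tangency or infinite flight in its past, then $x_{-m}$ is $m$-regular. By invariance, $E$ is null or conull near $x$. The same holds if the future of $x$ is nonsingular. Points with singular future lie on countably many decreasing curves, and points with singular past lie on countably many increasing curves. So only countably many points have both. Removing them leaves the interior of $M'_O$ connected, and hence $1_E$ is almost everywhere constant on $M'_O$.

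Two scatterers joined by a non-tangential flight have the same constant. Any two scatterers are linked by a chain of such flights, along a generic segment joining them. Hence $T'$ is ergodic. ∎

## 5. The defect as a zero-integral observable

Let $\ell$ be a standard pair on a curve $W\subset Y+z$, with probability $\mathbb P_\ell$ and expectation $\mathbb E_\ell$. In the next two statements it evolves under the **periodic** map $T$.

**Lemma 7.** For bounded functions $H$ of the itinerary and $u\in[-\pi,\pi]^2$,
$$|\mathbb E_\ell(H\circ T^k)-\bar\mu(H)|\le C|W|^{-\gamma}e^{-ck}\|H\|_\infty,\qquad |\mathbb E_\ell e^{iu\cdot\kappa_k}|\le C|W|^{-\gamma}e^{-ck|u|^2}.$$

*Proof.* By periodicity take $z=0$. For $\delta\in(0,1]$ we construct $f$ with $\|f\|\le C\delta^{-4}$ such that, for every $H$,
$$|\mathbb E_\ell H-\bar\mu(fH)|\le C\delta^{1/3}|W|^{-1}\|H\|_\infty.\tag{7}$$
If $|W|\le C\delta^{1/3}$, take $f=0$.

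Otherwise, translate $\ell$ by $v\in[0,\delta]$ in the $\varphi$ direction. By Lemma 5, all of $W$ except a set of length $C\delta$ is joined to the translate by homogeneous stable manifolds, and $H$ is constant on these. By (L3) and the regularity of the density, the integral of $H$ changes by at most the right side of (7).

Multiply the density by a Lipschitz cutoff vanishing within $C\delta$ of the ends of $W$, and average over $v$ against a smooth bump of width $\delta$. The resulting measure is supported where $\cos\varphi\ge c\delta$. Its density $f$ with respect to $\bar\mu$ satisfies $\|f\|\le C\delta^{-4}$ and (7).

Now use (3) with $\delta=e^{-ck/5}$ or $\delta=e^{-ck|u|^2/5}$. This gives both bounds with $|W|^{-1}$ in place of $|W|^{-\gamma}$. The trivial bounds and $\min(1,v)\le v^\gamma$ finish the proof. ∎

The next statement is the analogue, for standard pairs, of the splitting in [Ph, Proposition 4.3].

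**Proposition 8.** For all $k\ge0$,
$$|\mathbb P_\ell(T^ky\in Y)-c_k|\le C(1+|z|)^\gamma|W|^{-\gamma}(k+1)^{-1-\gamma/4}.$$

*Proof.* We may assume $k$ is large. The difference equals
$$(2\pi)^{-2}\int_{[-\pi,\pi]^2}\big(e^{iu\cdot z}\,\mathbb E_\ell e^{iu\cdot\kappa_k}-\bar\mu(e^{iu\cdot\kappa_k})\big)\,du.$$
By Lemma 7 and (3), the region $|u|>k^{-1/2}\log k$ contributes $O(|W|^{-\gamma}k^{-2})$.

In the remaining region put $K=\lceil\log^2k\rceil$ and write $\kappa_k=\kappa_K+\kappa_{k-K}\circ T^K$. By (4), $\mathbb P_\ell(|\kappa_1\circ T^j|>t)\le C/(t|W|)$ for every $j$. Hence $\mathbb E_\ell|\kappa_K|^\gamma\le CK|W|^{-\gamma}$, and likewise $\bar\mu(|\kappa_K|^\gamma)\le CK$.

Remove $z$ and $\kappa_K$ from the exponentials using $|e^{iv}-1|\le2|v|^\gamma$. Then apply Lemma 7 at time $K$ with $H=e^{iu\cdot\kappa_{k-K}}$. The integrand is at most
$$C|W|^{-\gamma}\big((|z|^\gamma+K)|u|^\gamma+e^{-cK}\big).$$
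The region has area $O(k^{-1}\log^2k)$, which gives the result. ∎

For $0<s<1$, let $\Gamma_s=\sum_{k\ge0}s^k1_Y\circ T^k$ be the periodic Green function. Define $\Gamma'_s$ on $M'$ to equal $\Gamma_s$ on the unchanged scatterers and the constant $a(s)$ on the added ones. By Proposition 8, for every standard pair $\ell$ on a curve $W\subset M'$ near the position $q$,
$$\mathbb E_\ell\Gamma'_s-a(s)\ \text{ converges as }s\uparrow1\text{ and has modulus at most }C(1+|q|)^\gamma|W|^{-\gamma}.\tag{8}$$
With conditional expectations taken under $\mu'$, define
$$d_s=\mathbb E[\Gamma'_s\mid\mathcal F_0]-a(s),\qquad h_s=\mathbb E[\Gamma'_s-s\,\Gamma'_s\circ T'\mid\mathcal F_1].$$

**Proposition 9.** As $s\uparrow1$, $h_s$ converges almost everywhere to a function $h$, and $|h_s|\le1_Y+CU1_{A'}\in L^1(\mu')$. The function $h-1_Y$ is supported on $A'$ and has integral zero.

*Proof.* Off $A'$, (6) gives $\Gamma'_s-s\Gamma'_s\circ T'=\Gamma_s-s\Gamma_s\circ T=1_Y$. Since $A',Y\in\mathcal F_1$, we get $h_s=1_Y$ there. On $A'$,
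$$h_s(x)=(1-s)a(s)+\big(\mathbb E_{V(x)}\Gamma'_s-a(s)\big)-s\,d_s(x_1).$$
The first term lies in $[0,1]$ and tends to zero. Convergence and domination follow from (8) and Lemma 6.

Since $T'$ preserves $\mu'$ and $\int\Gamma_s\,d\mu=(1-s)^{-1}$,
$$\int h_s\,d\mu'=(1-s)\int\Gamma'_s\,d\mu'=1-(1-s)\int_{\text{deleted}}\Gamma_s\,d\mu+(1-s)a(s)\,\mu'(\text{added}).$$
By (3), $\sup_z\bar\mu(\kappa_k=z)\le C/k$. Both corrections therefore tend to zero, and $\int h\,d\mu'=1=\mu'(Y)$. ∎

## 6. Proof of Theorem 3

Work with the probability $\mu'|_Y$. Let $0=R_0<R_1=R<R_2<\cdots$ be the successive visit times to $Y$, and let $T_Y$ be the induced map, which is ergodic. We use Kac's formula
$$\int_Y\sum_{j<R_N}f(x_j)\,d\mu'=N\int f\,d\mu'.\tag{9}$$
It holds with any set of finite positive measure in place of $Y$.

**The escape rate.** Put $\eta_s=a(s)\,\mathbb E[1-s^R\mid\mathcal F_0]\ge0$ on $Y$. Telescoping gives
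$$\Gamma'_s(x)-s^R\Gamma'_s(x_R)=\sum_{j<R}s^j(\Gamma'_s-s\Gamma'_s\circ T')(x_j).$$
Since $R$ is a stopping time, conditioning on $\mathcal F_0$ yields
$$\eta_s=\mathbb E\Big[\sum_{j<R}s^jh_s(x_j)+s^Rd_s(x_R)\,\Big|\,\mathcal F_0\Big]-d_s .$$
By Proposition 9, (5), (8) and (9), every term on the right converges with an integrable dominating function. The two terms involving $d_s$ have equal integrals in the limit, because $T_Y$ preserves the measure. Therefore
$$\eta_s\to\eta\ \text{ almost everywhere and in }L^1(Y),\qquad\int_Y\eta\,d\mu'=\int h\,d\mu'=1.\tag{10}$$
In particular, $(1-s)\sum_ks^k\mu'(Y\cap\{R>k\})\sim1/a(s)$. Karamata's Tauberian theorem and monotonicity give $\mu'(Y\cap\{R>n\})\sim1/a_n$.

**The exponential law.** Write $a=a(s)$ and $F_N=\mathbb E\,s^{R_N}$. We have
$$\mathbb E[s^{R_{j+1}}\mid\mathcal F_{R_j}]=s^{R_j}\big(1-\eta_s\circ T_Y^j/a\big),\tag{11}$$
so $F_N=1-a^{-1}\sum_{j<N}\mathbb E[s^{R_j}\,\eta_s\circ T_Y^j]$.

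The weights $s^{R_j}$ decrease and lie in $[0,1]$. By Abel summation, replacing $\eta_s$ by $1$ causes an error of at most
$$a^{-1}\Big(N\|\eta_s-\eta\|_1+\mathbb E\max_{i\le N}\Big|\sum_{j<i}(\eta-1)\circ T_Y^j\Big|\Big).$$
By (10), the ergodic theorem and uniform integrability, this tends to zero as $s\uparrow1$, uniformly for $N/a$ bounded. Thus $F_N=1-a^{-1}\sum_{j<N}F_j+o(1)$. The discrete Grönwall inequality gives $F_N=(1-1/a)^N+o(1)$.

Take $s=e^{-\lambda/n}$ and $N=\lfloor ta_n\rfloor$. By (2), $\mathbb E\,e^{-\lambda R_N/n}\to e^{-t}$ for every $\lambda>0$. Also
$$\mathbb E\,e^{-\lambda R_N/n}-e^{-\lambda}\le\mathbb P(R_N\le n)\le e^{\lambda}\,\mathbb E\,e^{-\lambda R_N/n}.$$
Letting $\lambda\to\infty$ on the left and $\lambda\to0$ on the right shows that $\mathbb P(R_N\le n)\to e^{-t}$. This is statement 1 for $f=1_Y$ and $\nu'=\mu'|_Y$.

For an ergodic map, a distributional limit of asymptotically invariant functions is the same under all absolutely continuous probabilities [Zw]. This and Hopf's ratio theorem give statement 1 in general.

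**The almost sure bound.** By (10), for large $n_0$ the function $\eta_*=\inf_{n\ge n_0}\eta_{\exp(-1/n)}$ has a positive integral $2c_*$. Take $s=e^{-1/n}$ with $n\ge n_0$. By (11), $s^{R_N}\exp(a^{-1}\sum_{j<N}\eta_*\circ T_Y^j)$ has expectation at most one. Hence
$$\mathbb P\Big(R_N\le n,\ \sum_{j<N}\eta_*\circ T_Y^j\ge c_*N\Big)\le e^{1-c_*N/a}.$$
Since $a\le C\log n$, this is summable in $n$ when $N=\lceil C'\log^2n\rceil$ with $C'$ large. The Borel–Cantelli lemma and the ergodic theorem give $S_n1_Y=O(\log^2n)$ almost everywhere on $Y$. Ergodicity and Hopf's theorem give statement 2. ∎

## 7. Proof of Theorem 1

### Step 1: reductions

It suffices to couple any $\nu'$ with $\bar\mu$ so that (1) holds with probability arbitrarily close to one. Indeed, the case $Q'=Q$ of that statement couples $\nu$ with $\bar\mu$. Gluing gives a coupling of $\nu'$ and $\nu$ for which (1) has probability at least $1/2$. Keep its restriction to the event (1), and repeat with the remaining marginals, which are again absolutely continuous. The sum of these restrictions is the required coupling.

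By martingale convergence, we may also assume that the density of $\nu'$ is bounded, is $\mathcal F_{m_0}$-measurable for some $m_0$, and is supported on a finite union $Y_1$ of sets $M'_O$. For $k\ge m_0$, conditional laws given $\mathcal F_k$ are then the same under $\nu'$ and $\mu'$. Constants may now depend on $\nu'$.

Take $m\ge m_0$ large. Put $K_k=\lceil C_1\log k\rceil$, with $C_1$ a large constant, and $\beta_k=\log^{18}k$. Let $\zeta$ be the first $k\ge m$ with $S_{k+1}1_{Y_1}>\log^3k$. By Theorem 3, $\nu'(\zeta<\infty)\to0$ as $m\to\infty$. By (9) for $Y_1$, every $f\ge0$ satisfies
$$\mathbb E_{\nu'}\sum_{m\le k<\min(\zeta,n)}f(x_k)\le C\log^3n\int f\,d\mu'.\tag{12}$$

### Step 2: flights following a visit to the defect

Define the *shadow* $\sigma^k=(\sigma^k_j)_{j\ge k}$ by $\sigma^k_j=\omega_{j-k}(x_k)$. It is the itinerary the particle would follow if the table became periodic at time $k$. If $x_k$ lies on an added scatterer, let $\sigma^k$ instead be an independent stationary itinerary. Write $|\omega|$ for the distance between the two scatterers of a symbol $\omega$.

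Call $k$ *bad* if $m\le k<\zeta$, $x_k\in A'$, and
$$\max(\tau(x_j),|\sigma^k_j|)>\beta_k\quad\text{for some }j\in[k,k+K_k].$$

For $2^i\le k<2^{i+1}$ we have $K_k\le Ci$ and $\beta_k\ge ci^{18}$. By Lemma 6, the part of $A'$ where $\langle x\rangle\ge i^6$ has measure $O(i^{-6})$. The rest lies on $O(i^{12})$ scatterers. Apply (4), for both tables, on each of them. The total measure of points of $A'$ that can produce a bad time in this range, averaged over the auxiliary itinerary, is at most
$$Ci^{-6}+Ci^{12}\cdot i\cdot i^{-18}\le Ci^{-5}.$$
By (12),
$$\sum_k\mathbb P(k\text{ is bad})\le C\sum_{i\ge\lfloor\log_2m\rfloor}i^{-2}\longrightarrow0\quad\text{as }m\to\infty.\tag{13}$$

### Step 3: replacing the dynamics one step at a time

A *pattern* is a sequence $\Xi=(\Xi_j)_{j>m+K_m}$ of symbols and blanks. A point $y\in Y$ *fits* $\Xi$ if $\omega_j(y)=\Xi_j$ whenever $\Xi_j$ is a symbol, and $|\omega_j(y)|\le\beta_j$ whenever $\Xi_j$ is blank.

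For a random pattern, let $\Delta(\Xi)$ be the infimum of $\mathbb P(y\text{ does not fit }\Xi)$ over all couplings in which $y$ has law $\bar\mu$. This depends only on the law of $\Xi$. By gluing couplings, it is 1-Lipschitz for total variation distance.

For $m\le k\le\zeta$ define a pattern $\Xi^k$ as follows.

- Position $j$ is blank if $j\in[i,i+K_i]$ for some $i\in[m,k)$ with $x_i\in A'$.
- Any other position $j<k$ carries the true symbol $\omega_0(x_j)$. Here $x_j\notin A'$, so the flight is the same in both tables.
- Any other position $j\ge k$ carries the shadow symbol $\sigma^k_j$.

For $k>\zeta$ put $\Xi^k=\Xi^\zeta$.

The first pattern $\Xi^m$ is a tail of $\sigma^m$. Lemma 4 gives $\mathbb P(|W(x_m)|<\varepsilon\mid\mathcal F_0)\le C\varepsilon/|W(x)|$ under $\mu'$. Together with (5), this bounds $\mathbb E_{\nu'}|W(x_m)|^{-\gamma}$ uniformly in $m$. Conditioning on $\mathcal F_m$ and using Lemma 7, we get
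$$\Delta(\Xi^m)\le Ce^{-cK_m}.\tag{14}$$

We claim that
$$\Delta(\Xi^{k+1})\le\Delta(\Xi^k)+\mathbb P(k\text{ is bad})+Ck^{-2}.\tag{15}$$
Let $G_k=\{k<\zeta,\ x_k\in A'\}\in\mathcal F_{k+1}$. Off $G_k$ we have $\Xi^{k+1}=\Xi^k$, by (6).

Let $\widehat\Xi$ be obtained from $\Xi^k$ by blanking the positions in $[k,k+K_k]$ when $G_k$ occurs. If $y$ fits $\Xi^k$ and $k$ is not bad, then $y$ fits $\widehat\Xi$. So
$$\Delta(\widehat\Xi)\le\Delta(\Xi^k)+\mathbb P(k\text{ is bad}).$$

On $G_k$, the patterns $\widehat\Xi$ and $\Xi^{k+1}$ agree up to position $k+K_k$, and that common part is $\mathcal F_{k+1}$-measurable. Their remaining parts are tails of $\sigma^k$ and $\sigma^{k+1}$. Given $\mathcal F_{k+1}$, the points $x_k$ and $x_{k+1}$ are distributed as standard pairs on $V(x_k)$ and $W(x_{k+1})$. By Lemma 7, the conditional law of each tail is within $CU(x_k)e^{-cK_k}$ of the stationary law in total variation. On an added scatterer it is exactly stationary.

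The laws of $\widehat\Xi$ and $\Xi^{k+1}$ therefore differ by at most
$$Ce^{-cK_k}\,\mathbb E_{\nu'}(U1_{A'})(x_k)\le Ce^{-cK_k}\int_{A'}U\,d\mu'\le Ck^{-2}.$$
Here we used $\nu'\le C\mu'$, invariance of $\mu'$, Lemma 6 and the choice of $C_1$. This proves (15).

Each coordinate of $\Xi^k$ is eventually constant, which defines a limit pattern $\Xi^\infty$. Couplings of $\Xi^k$ with the stationary itinerary form a tight family in the product topology, and fitting is a closed condition. Hence $\Delta(\Xi^\infty)\le\liminf_k\Delta(\Xi^k)$. By (13)–(15), this tends to zero as $m\to\infty$.

Gluing now gives a coupling of $\nu'$ and $\bar\mu$ such that, with probability arbitrarily close to one, $\zeta=\infty$, no time is bad, and $y$ fits $\Xi^\infty$.

### Step 4: comparing the trajectories

Work on that event. By Theorem 3, the number of blanks up to time $n$ is at most
$$(K_n+1)S_{n+1}1_{A'}=O(\log^3n).$$
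At each blank both flights have length $O(\log^{18}n)$. The blanks thus contribute $O(\log^{21}n)$ to (1). The flights up to time $m+K_m$ contribute a finite constant.

On each stretch without blanks, the two particles hit the same sequence of scatterers up to one translation. Their displacements over the stretch therefore differ by $O(1)$.

Their travel times also differ by $O(1)$. To see this, consider broken lines with fixed endpoints and with intermediate vertices in prescribed convex scatterers. Their length is a convex function of the vertices, and the reflection law gives the first-order condition for a minimum. So a billiard path minimizes this length. Moving the endpoints within their scatterers changes the minimum by $O(1)$.

There are $O(\log^3n)$ stretches up to time $n$, so (1) follows.

Finally, write a time $t$ as $(1-\theta)t'_n+\theta t'_{n+1}$ with $\theta\in[0,1)$, so that $n\le t/\tau_{\min}$. Put $\tilde t=(1-\theta)t_n+\theta t_{n+1}$. By (1), both $|q'(t,x)-q(\tilde t,y)|$ and $|t-\tilde t|$ are $O(\log^{21}t)$. The particle has unit speed, so $|q'(t,x)-q(t,y)|=O(\log^{21}t)$. ∎

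## References

- [BT] P. Bálint, D. Terhesiu, *Generalized law of the iterated logarithm for the Lorentz gas with infinite horizon*, arXiv:2403.19582.
- [Bl] P. Bleher, *Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon*, J. Stat. Phys. 66 (1992).
- [BS] L. Bunimovich, Ya. Sinai, *Statistical properties of Lorentz gas with periodic configuration of scatterers*, Comm. Math. Phys. 78 (1981).
- [BSC] L. Bunimovich, Ya. Sinai, N. Chernov, *Statistical properties of two-dimensional hyperbolic billiards*, Russian Math. Surveys 46 (1991).
- [CL] G. Canestrari, M. Lenci, *K-mixing for aperiodic Lorentz gases*, arXiv:2607.24498.
- [Ch] N. Chernov, *Decay of correlations and dispersing billiards*, J. Stat. Phys. 94 (1999).
- [CD] N. Chernov, D. Dolgopyat, *Anomalous current in periodic Lorentz gases with infinite horizon*, Russian Math. Surveys 64 (2009).
- [CM] N. Chernov, R. Markarian, *Chaotic Billiards*, AMS, 2006.
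- [DN] D. Dolgopyat, P. Nándori, *Infinite measure mixing for some mechanical systems*, arXiv:1812.01174.
- [DSV1] D. Dolgopyat, D. Szász, T. Varjú, *Recurrence properties of planar Lorentz process*, Duke Math. J. 142 (2008).
- [DSV2] D. Dolgopyat, D. Szász, T. Varjú, *Limit theorems for locally perturbed planar Lorentz processes*, Duke Math. J. 148 (2009).
- [Le] M. Lenci, *Aperiodic Lorentz gas: recurrence and ergodicity*, Ergodic Theory Dynam. Systems 23 (2003).
- [PS] D. Paulin, D. Szász, *Locally perturbed random walks with unbounded jumps*, arXiv:1009.3223.
- [Pe] F. Pène, *Limit theorems for Birkhoff sums and local times of the periodic Lorentz gas with infinite horizon*, arXiv:2312.02689.
- [PTe] F. Pène, D. Terhesiu, *Sharp error term in local limit theorems and mixing for Lorentz gases with infinite horizon*, arXiv:2001.02270.
- [PTh] F. Pène, D. Thomine, *Central limit theorems for the $\mathbb Z^2$-periodic Lorentz gas*, Israel J. Math. 241 (2021).
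- [Ph] M. Phalempin, *Averaging theorems for slow fast systems in $\mathbb Z$-extensions (discrete time)*, arXiv:2401.11277.
- [Sz] D. Szász, *Random walks and Lorentz processes*, arXiv:2501.01378.
- [SV1] D. Szász, T. Varjú, *Local limit theorem for the Lorentz process and its recurrence in the plane*, Ergodic Theory Dynam. Systems 24 (2004).
- [SV2] D. Szász, T. Varjú, *Limit laws and recurrence for the planar Lorentz process with infinite horizon*, J. Stat. Phys. 129 (2007).
- [Yo] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).
- [Zw] R. Zweimüller, *Mixing limit theorems for ergodic transformations*, J. Theoret. Probab. 20 (2007).
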